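\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title{Counterexamples to Hartshorne's conjecture on Chow groups of hypersurfaces}
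\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hartshorne's conjecture predicts that a smooth complex hypersurface $X$ of dimension $n$ has $\CH^i(X)=\ZZ$ for $i<n/2$. We disprove it in every dimension $n\geq 7$. The smallest example is a Fano hypersurface of degree $7$ in $\PP^8$, defined over $\QQ$, with a torsion cycle of codimension $3$ that is not algebraically trivial. Such cycles occur in every codimension $i$ with $2n/5<i<n/2$. Applications to unramified cohomology and to isolated hypersurface singularities are given. The conjecture with rational coefficients remains open.
\end{abstract}

\section{Introduction}

This paper is about the following conjecture, which goes back to a question of Hartshorne \cite[p.~142]{Ha}. We state it as it appears in Dao's paper \cite[Conjecture 1.2]{Da}.

\begin{conj}\label{har}
If $X\subset \PP^{n+1}_{\CC}$ is a smooth hypersurface, then $\CH^i(X)=\ZZ$ for all $i<n/2$.
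\end{conj}

By the Lefschetz hyperplane theorem, the conjecture says that homological and rational equivalence agree in these codimensions. For $i=1$ it is the Grothendieck--Lefschetz theorem. A local version led Dao to predict that Hochster's pairing $\theta$ vanishes over isolated hypersurface singularities of even dimension. That prediction has been confirmed in many cases \cite{MPSW,BvS,PV,Wa}, by arguments that bypass \ref{har}. With rational coefficients, \ref{har} follows from the Bloch--Beilinson conjectures and is known when the degree is small enough \cite{Pa,ELV}; see \cite{La} for a recent discussion.

We show that Conjecture \ref{har} is false. Call an element of $\CH^i(X)$ an \emph{indivisible torsion class} if it has finite order and does not lie in $2\CH^i(X)$. On a smooth hypersurface such a class is homologically trivial, because the cohomology is torsion-free. It is not algebraically trivial, because algebraically trivial cycles form a divisible group. So the conjecture fails even modulo algebraic equivalence.

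\begin{thm}\label{main1}
Let $n\geq 7$ and $i=\lfloor (n-1)/2\rfloor$, and let $d=7$ or $d\geq 9$. There is a smooth hypersurface $X\subset\PP^{n+1}_{\CC}$ of degree $d$, defined over $\QQ$, such that $\CH^i(X)$ contains an indivisible torsion class.
\end{thm}

No smaller dimension or codimension is possible for a torsion counterexample (see \ref{sharp}). Nor can the conjecture be repaired by subtracting a constant from the bound $n/2$:

\begin{thm}\label{main2}
Let $d\geq 7$ be odd and let $2n/5<i<n/2$. There is a smooth hypersurface $X\subset\PP^{n+1}_{\CC}$ of degree $d$ such that $\CH^i(X)$ contains an indivisible torsion class.
\end{thm}

All our cycles are torsion, so they say nothing against the rational form of \ref{har}. Torsion in Griffiths groups has been found before, for instance in \cite{Sc,S2,Al}; see also \cite{RC} for a rationally connected variety with nonzero Griffiths group. Those examples do not lie in the range of \ref{har}. The closest precedent we know is over non-closed fields: Karpenko \cite{Kar} found torsion in $\CH^2$ of the quadric of an anisotropic $3$-fold Pfister form. We place a family of these quadrics inside a smooth complex hypersurface, as a divisor. The main difficulty is that such families degenerate, and the degenerations tend to force singularities on the hypersurface.

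Section 2 collects background. In Section 3 we overcome this difficulty with one explicit polynomial $W$ in $36$ variables whose singular locus has codimension at least $10$. Substituting general forms for the variables gives smooth hypersurfaces in $\PP^8$ and $\PP^9$.

In Section 4 we write down an unramified cohomology class of degree $4$ on these hypersurfaces and deduce the cases $n=7,8$ of \ref{main1}. Using a Pfister quadric to kill residues is an idea of Colliot-Th\'el\`ene and Ojanguren \cite{CO}. Schreieder \cite{S1} applied it to singular degenerations of hypersurfaces, whereas our class lives on the smooth hypersurface itself. The link between such classes and torsion cycles of codimension $3$ is due to Voisin \cite{Voi} and Ma \cite{Ma}.

Section 5 completes the proofs of \ref{main1} and \ref{main2} by means of cones and joins, in the spirit of Shioda and Katsura \cite{SK}. In Section 6 we give some further consequences, among them the failure of the local version of \ref{har} (see \ref{local}).

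\section{Notation and preliminary results}

Varieties are over $\CC$ unless we say otherwise, and $h$ denotes the hyperplane class. If $X$ is a smooth hypersurface of dimension $n$ and $j<n$, then $H^j(X,\ZZ)$ is $0$ for odd $j$ and $\ZZ h^{j/2}$ for even $j$.

\medskip
\textbf{Symbols.}
Let $m$ be a power of $2$. Let $L$ be a field of characteristic not $2$ that contains $\sqrt{-1}$ and the $m$-th roots of unity. We write $H^q(L,\ZZ/m)$ for Galois cohomology and suppress Tate twists. An element $c\in L^*$ has a class $(c)\in H^1(L,\ZZ/2)$, and
\[
(c)(c)=0,\qquad (c)(c-1)=0 .
\]
If the Pfister form $\pf{b_1,b_2,b_3}=\langle 1,b_1\rangle\otimes\langle 1,b_2\rangle\otimes\langle 1,b_3\rangle$ is isotropic, then $(b_1)(b_2)(b_3)=0$; see \cite{EKM} for this and other facts on quadratic forms. The map $H^4(L,\ZZ/2)\to H^4(L,\ZZ/m)$ is injective by the norm residue theorem \cite{Voe}. Consequently:
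\begin{equation}\label{red}
\text{if } w\in H^4(L,\ZZ/m) \text{ and } \tfrac m2\, w=0, \text{ then } w \text{ reduces to } 0 \text{ in } H^4(L,\ZZ/2).
\end{equation}

\medskip
\textbf{Unramified cohomology.}
Let $U$ be a smooth variety over a field, not necessarily proper. The group $H^q_{\nr}(U,\ZZ/m)$ consists of the classes over the function field that have no residue along any prime divisor of $U$. It equals $H^0(U,\cH^q(\ZZ/m))$, where $\cH^q$ is the Zariski sheaf associated with $H^q$. It is contravariant in $U$ and homotopy invariant \cite{BO,Ro}. We say that $u\in H^4_{\nr}(U,\ZZ/2)$ \emph{lifts modulo $m$ on $U$} if it is the reduction of a class in $H^4_{\nr}(U,\ZZ/m)$.

The next lemma is a variant of results in \cite{Voi,Ma}.

\begin{lem}\label{bo}
Let $U$ be a smooth variety such that $H^5(U,\ZZ)=0$ and $H^6(U,\ZZ)$ is torsion-free. Suppose that some $u\in H^4_{\nr}(U,\ZZ/2)$ fails to lift modulo some power $m$ of $2$. Then $\CH^3(U)$ contains an indivisible torsion class.
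\end{lem}

\begin{proof}
Consider the spectral sequence $E_2^{p,q}=H^p(U,\cH^q(\ZZ))\Rightarrow H^{p+q}(U,\ZZ)$ of \cite{BO}. Its terms vanish for $p>q$, and $E_2^{3,3}$ is $\CH^3(U)$ modulo algebraic equivalence. The sheaves $\cH^q(\ZZ)$ are torsion-free \cite[Th\'eor\`eme 3.1]{CV}. As $H^5(U,\ZZ)=0$, the maps $d_2\colon E_2^{1,4}\to E_2^{3,3}$ and $d_3\colon E_3^{0,5}\to E_3^{3,3}$ are injective. The cokernel of $d_2$ is then an extension of a subgroup of $H^6(U,\ZZ)$ by $E_3^{0,5}$, so it is torsion-free. Thus $E_2^{1,4}$ and $E_2^{3,3}$ have the same torsion subgroup $G$.

Multiplication by $m$ on $\cH^4(\ZZ)$ gives an exact sequence
\[
0\to H^0(U,\cH^4(\ZZ))/m\to H^4_{\nr}(U,\ZZ/m)\to G[m]\to 0 .
\]
Reduction modulo $2$ is surjective on the left term and is multiplication by $m/2$ on the right term. If $G=2G$, it is therefore surjective on the middle term, contrary to the hypothesis. So $E_2^{3,3}$ has a torsion element that is not divisible by $2$. This element lifts to a torsion class in $\CH^3(U)$, because the kernel of $\CH^3(U)\to E_2^{3,3}$ is divisible.
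\end{proof}

\begin{lem}\label{spec}
Let $\cO$ be a discrete valuation ring of characteristic $0$ that contains $1/2$ and the $m$-th roots of unity. Let $\mathcal V$ be a smooth $\cO$-scheme with geometrically integral fibers. Let $w$ be a class with $\ZZ/m$ coefficients that is unramified on the generic fiber. After adjoining an $m$-th root of a uniformizer to $\cO$, the class $w$ has no residue along the special fiber, and its value $\bar w$ there is unramified on the special fiber.
\end{lem}

\begin{proof}
The base change multiplies the residue by $m$, which kills it. Let $\pi$ be the new uniformizer. The only residue of $(\pi)\cup w$ on $\mathcal V$ is $\pm\bar w$, along the special fiber. Residue maps on an excellent scheme form a complex \cite[Proposition 1.7]{Kat}, so $\bar w$ has no residues.
\end{proof}

\textbf{Linear schemes.}
The linear schemes form the smallest class that contains the affine spaces and has the following property: if $Z\subset Y$ is closed and two of $Z$, $Y$, $Y\setminus Z$ are in the class, then so is the third. If $Y$ is linear, then
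\begin{equation}\label{kun}
\CH_*(Y')\otimes\CH_*(Y)\cong\CH_*(Y'\times Y)
\end{equation}
for every variety $Y'$; see \cite{To}.

\section{A polynomial with small singular locus}

Take a generic symmetric $5\times5$ matrix $A$, a generic alternating $5\times 5$ matrix $S$, two generic vectors $v,x$ of length $5$, and one more variable $y$. These are $36$ variables in all. Let $P$ be the vector of signed $4\times4$ Pfaffians of $S$, with $P_5=S_{12}S_{34}-S_{13}S_{24}+S_{14}S_{23}$. Then $SP=0$ and $\adj S=PP^T$. The polynomial $\det(A+\lambda S)$ is even in $\lambda$, so we may define $\Delta=\Delta(A,S)$ by
\begin{equation}\label{det}
\det(A+\lambda S)=\det A+\lambda^2\Delta+\lambda^4P^TAP .
\end{equation}
If $A=\diag(a_1,\dots,a_5)$, then $\Delta=\sum_{i<j}\big(\prod_{l\neq i,j}a_l\big)S_{ij}^2$. Put
\begin{gather*}
\nu=v^TAv,\qquad g=\det A-\nu,\qquad F=x^TAx+2v^TSx+\Delta+2v^TAP,\\
W=F+yg .
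\end{gather*}
Note that $F$ is a quadratic form in $(x,S)$ whose coefficients depend on $(A,v)$. All these polynomials are invariant under $\SL_5$, which acts on $A,S$ as on bilinear forms and on $v,x$ as on vectors. Let $\cW\subset\Aa^{36}$ be the hypersurface $W=0$, let $\Sigma$ be its singular locus, and put $\cW^\circ=\cW\setminus\Sigma$. Let $B\subset\Aa^{20}$ be the hypersurface $g=0$ in the space of pairs $(A,v)$.

\begin{rmk}
The formulas were suggested by Schwarz's invariant theory of $\mathrm{Spin}_7$ \cite{Sw}. The polynomial $g$ is modeled on the relation among the invariants of five spinors, and $F$ on the Gram form of their covariants. The proofs do not use this.
\end{rmk}

\begin{prop}\label{sing}
$\Sigma$ has codimension at least $10$ in $\Aa^{36}$.
\end{prop}

\begin{proof}
We must show that $\dim\Sigma\leq26$. First fix a value $y=\eta^2\neq0$ and put
\[
M=A+S/\eta,\qquad v'=v-P/y,\qquad p=x+\eta v',\qquad q=x-\eta v' .
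\]
The entries of $M,p,q$ are coordinates on this slice $\Aa^{35}$. By \eqref{det} and $SP=0$,
\begin{align*}
y\det M&=y\det A+\Delta+P^TAP/y,\\
p^TMq&=x^TAx+2v^TSx-y\nu+2v^TAP-P^TAP/y .
\end{align*}
Hence $W=y\det M+p^TMq$, and the critical points on the slice satisfy
\[
Mq=0,\qquad p^TM=0,\qquad y\adj M=-qp^T .
\]
These equations force $M$ to be singular. If $M$ has rank $4$, it determines $(p,q)$ up to one scalar, which gives dimension at most $24+1$. If $M$ has rank $r\leq3$, then $p=0$ or $q=0$, which gives dimension at most $r(10-r)+5-r\leq23$. Letting $y$ vary, we see that the part of $\Sigma$ where $y\neq0$ has dimension at most $26$.

Now let $y=0$. A point of $\Sigma$ is then a critical point of $F$. Differentiating in $v$ and in $x$ gives
\[
Sx+AP=0,\qquad Ax=Sv .
\]
The alternating matrices of rank $4$ and of rank $2$ form single $\SL_5$-orbits, of dimensions $10$ and $7$. So there are three cases.

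(a) $S=e_1\wedge e_2+e_3\wedge e_4$, so that $P=e_5$. The first equation determines the last column of $A$ from $x$, and the second then determines $v_1,\dots,v_4$. At most $10+5+1=16$ parameters remain, and the total is at most $26$.

(b) $S=e_4\wedge e_5$. Then $P=0$ and $\Delta=\det A'$, where $A'$ is the upper left $3\times3$ block of $A$. The first equation gives $x_4=x_5=0$, and the second determines $v_4,v_5$. Differentiating in $A'$ gives $x'x'^T=-\adj A'$ for $x'=(x_1,x_2,x_3)^T$, so $A$ determines $x$ up to sign. At most $15+3$ parameters remain, and the total is at most $25$.

(c) $S=0$. Differentiating in $A$ gives $x=0$, and the total is at most $20$.
\end{proof}

Over most of $B$, the form $F$ is similar to a Pfister form modulo its radical:

\begin{lem}\label{pfister}
Let $\cO$ be a local ring containing $1/2$, and let $(A,v)$ be a pair over $\cO$ such that $\det A=\nu$ is a unit. Let $\langle a_1,\dots,a_4\rangle$ be a diagonalization of $A$ on $v^\perp$, and put $b_i=\nu a_i$. Then $\nu F$ is the orthogonal sum of $\pf{b_1,b_2,b_3}$ and a zero form. The linear form $v^TAx$ vanishes on the radical.
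\end{lem}

\begin{proof}
Multiplying $a_1$ by the square of a unit and acting by $\SL_5(\cO)$, we may assume that $A=\diag(a_1,\dots,a_5)$ and $v=e_5$. Then $a_5=\nu$ and $a_1a_2a_3a_4=1$. Completing squares gives
\[
F=\sum_{i=1}^4a_i\Big(x_i+\frac{S_{5i}}{a_i}\Big)^2+a_5x_5^2+a_5\sum_{j=2}^4a_1a_j\Big(S_{kl}\pm\frac{S_{1j}}{a_1a_j}\Big)^2,
\]
where $\{j,k,l\}=\{2,3,4\}$ and $k<l$. So the nondegenerate part of $\nu F$ is
\[
\langle b_1,b_2,b_3,b_4,1,b_1b_2,b_1b_3,b_1b_4\rangle .
\]
This is $\pf{b_1,b_2,b_3}$, since $b_4\equiv b_1b_2b_3$ modulo squares. Finally, $v^TAx=a_5x_5$.
\end{proof}

Fix $d=7$ or $d\geq9$. Put $(w_1,\dots,w_5)=(\frac12,\frac12,\frac12,\frac12,\frac12)$ if $d$ is odd, and $(w_1,\dots,w_5)=(1,1,1,1,0)$ if $d$ is even. Let $\sigma=\sum w_i$. Give the variables the following weights:
\[
\begin{array}{c|c|c|c|c}
A_{ij}&v_i&x_i&S_{ij}&y\\ \hline
w_i+w_j&\sigma-w_i&\frac d2-w_i&\frac d2-\sigma+w_i+w_j&d-2\sigma
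\end{array}
\]
They are nonnegative integers, and only $A_{55}$ can have weight $0$. The polynomial $W$ is homogeneous of weight $d$, and $\det A$ and $\nu$ have weight $2\sigma$. For $d=7$ the weights of $A,v,x,S,y$ are $1,2,3,2,2$.

Let $N\in\{8,9\}$. A \emph{substitution} $\varphi$ assigns to each variable a form in $\xi_0,\dots,\xi_N$ whose degree is the weight of that variable. It defines the hypersurface $X_\varphi=\{W\circ\varphi=0\}\subset\PP^N$. Put
\[
\Gamma=\cW\cap\big(\{\nu=\det A=0\}\cup\{v=0\}\cup\{g=v^TAx=0\}\big).
\]

\begin{lem}\label{general}
For $\varphi$ in a dense open set of substitutions, the following hold:
\begin{enumerate}
\item $X_\varphi$ is a smooth hypersurface of degree $d$, and $\varphi^{-1}(\Sigma)$ is empty in $\PP^N$;
\item none of $\nu$, $\det A$, $g$ vanishes identically on $X_\varphi$, and $\varphi^{-1}(\Gamma)$ has codimension at least $2$ in $X_\varphi$.
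\end{enumerate}
\end{lem}

\begin{proof}
Evaluation at any $\xi\neq0$ is a surjective linear map from the space of substitutions to $\Aa^{36}$. So for general $\varphi$, the preimage in $\PP^N$ of a given $\Gm$-stable closed set of codimension $c$ has codimension at least $c$. By \ref{sing}, $\varphi^{-1}(\Sigma)$ is empty. Over the set of $\varphi$ with this property the total space of the family $X_\varphi$ is smooth, and generic smoothness gives (1).

The form $F$ is nonzero whenever $(A,v)\neq0$. So away from the origin, the fibers of $\cW\to\Aa^{20}$ are hypersurfaces in $\Aa^{16}$. Hence $\nu$, $\det A$ and $g$ cut out divisors in $\cW$, and the first two pieces of $\Gamma$ have codimension at least $2$ in $\cW$. So does the third, because $F$ has rank $8$ at the points of $B$ where $\nu\neq0$. This gives (2).
\end{proof}

We call such a substitution \emph{good}.

\section{Hypersurfaces of dimensions seven and eight}

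Let $\varphi$ be good and put $X=X_\varphi$. Setting $\xi_0=1$, we regard $A,v,x,S,y$ as having entries in $L=\CC(X)$. The form $\nu A$ represents $1$, so $\nu A\cong\langle1,b_1,b_2,b_3,b_4\rangle$ for some $b_i\in L^*$. Put $\delta=\det A/\nu$, and note that $\delta\equiv b_1b_2b_3b_4$ modulo squares. Define
\begin{equation}\label{u}
u=(\delta-1)(b_1)(b_2)(b_3)\in H^4(L,\ZZ/2).
\end{equation}

This class does not depend on the $b_i$. Indeed, $(\delta-1)(b_1)(b_2)(\delta)=0$ shows that $b_3$ may be replaced by $b_4$, so the expression is symmetric in $b_1,\dots,b_4$. It is unchanged when $\langle b_1,b_2\rangle$ is replaced by an isometric form. Witt's cancellation and chain equivalence theorems now prove the claim.

Nor does $u$ depend on the affine chart. Passing to another chart leaves $\delta$ unchanged. It replaces $\nu A$ by an isometric form, because $2\sigma\equiv 2w_i\pmod 2$ for all $i$.

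\begin{prop}\label{unram}
The class $u$ is unramified on $X$.
\end{prop}

\begin{proof}
Let $\cO$ be the local ring of a prime divisor of $X$, and work in a chart that meets this divisor. Residues can be computed over the henselization $\cO^h$. By \ref{general}, at least one of $\nu$ and $\det A$ is a unit, and $v$ is nonzero in the residue field.

If $\det A$ is not a unit, then $\delta-1$ reduces to $-1$. So it is a square in $\cO^h$, and $u$ vanishes over the fraction field of $\cO^h$.

If $\nu$ is not a unit, then $A$ is unimodular and its reduction is isotropic. Hence $\nu A$ is isotropic over the fraction field of $\cO^h$. There we can take $b_1=-1$, and again $u$ vanishes.

Suppose that both are units. Take $b_i=\nu a_i$, where $\langle a_1,\dots,a_4\rangle$ diagonalizes $A$ on $v^\perp$ over $\cO$. Since $\delta-1=g/\nu$, there is no residue if $g$ is a unit. Otherwise the residue is a multiple of $(\bar b_1)(\bar b_2)(\bar b_3)$. In that case $g$ and $F=-yg$ vanish in the residue field, while $v^TAx$ does not, by \ref{general}. Then \ref{pfister} shows that $\pf{\bar b_1,\bar b_2,\bar b_3}$ is isotropic, and the residue is $0$.
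\end{proof}

We shall test $u$ on a degenerate member of the family. Name eight of the affine coordinates on the chart $\xi_0=1$ as $a_1,\dots,a_4,x_1,\dots,x_4$. Let $\varphi_0$ be the substitution given on this chart by
\[
A=\diag(a_1,a_2,a_3,a_4,1),\quad v=e_5,\quad x=(x_1,x_2,x_3,x_4,1)^T,\quad S=0,\quad y=x_1 .
\]
It is homogenized with powers of $\xi_0$, which is possible because $y$ has positive weight. Here $\nu=1$ and $g=a_1a_2a_3a_4-1$.

\begin{prop}\label{model}
Let $k$ be an algebraically closed field of characteristic not $2$. Let $V$ be the smooth locus of the hypersurface
\[
1+a_1x_1^2+a_2x_2^2+a_3x_3^2+a_4x_4^2+x_1(a_1a_2a_3a_4-1)=0
\]
in $\Aa^8_k$. Then:
\begin{enumerate}
\item the class $u_0=(a_1a_2a_3a_4-1)(a_1)(a_2)(a_3)$ is nonzero in $H^4(k(V),\ZZ/2)$;
\item there is an integer $e>0$ that kills $H^4_{\nr}(V,\ZZ/m)$ for every power $m$ of $2$.
\end{enumerate}
\end{prop}

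\begin{proof}
Let $K=k(a_1,\dots,a_4)$. The generic fiber $V_K$ of $V\to\Aa^4$ is an affine quadric threefold. Its projective closure and its hyperplane section at infinity are smooth.

(1) Let $\widehat K=k(a_1,a_2,a_3)((1/a_4))$. In this field $g\equiv a_1a_2a_3a_4$ modulo squares. So $u_0$ becomes $(a_4)(a_1)(a_2)(a_3)$, which is nonzero, as one sees by taking residues. Also $g^2-4a_1$ is a square in $\widehat K$, so $V_K$ has a $\widehat K$-point with $x_2=x_3=x_4=0$. Thus $\widehat K(V_K)$ is purely transcendental over $\widehat K$, and $u_0$ remains nonzero in it.

(2) Choose a finite separable extension $K'/K$ with $V_{K'}\cong\SL_2$. This variety is a Zariski locally trivial $\Aa^1$-bundle over $\Aa^2\setminus0$, so its unramified classes come from $K'$. Let $w\in H^4_{\nr}(V,\ZZ/m)$. By corestriction, $[K':K]\,w$ is the image of a class $w_0\in H^4(K,\ZZ/m)$.

Let $Y$ be a prime divisor of $\Aa^4$. At most one $a_i$ vanishes on $Y$, so the fiber of $V$ over the generic point of $Y$ is geometrically integral. It has a smooth point over an extension of $k(Y)$ of degree at most $2$. Since $w$ is unramified, the residue of $w_0$ along $Y$ dies in the function field of this fiber. It therefore dies in that extension, and so is killed by $2$. We conclude that $2w_0\in H^4_{\nr}(\Aa^4_k,\ZZ/m)=0$. Take $e=2[K':K]$.
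\end{proof}

Substitutions with integer coefficients that are congruent to $\varphi_0$ modulo $3$ are Zariski dense. So some of them are good.

\begin{thm}\label{seven}
Let $N\in\{8,9\}$, and let $\varphi$ be a good substitution with integer coefficients such that $\varphi\equiv\varphi_0\pmod 3$. Put $X=X_\varphi$. For large $m$, the class $u$ does not lift modulo $m$ on the affine part $X^{\rm aff}=X\cap\{\xi_0\neq0\}$. Consequently $\CH^3(X)$ contains an indivisible torsion class.
\end{thm}

\begin{proof}
Suppose that $u$ is the reduction of $w\in H^4_{\nr}(X^{\rm aff},\ZZ/m)$, where $m\geq4$. The class $w$ descends to a finitely generated subfield $L_0\subset\CC$ containing the $m$-th roots of unity. It has only finitely many residues there. After enlarging $L_0$, we may thus assume that $w$ is unramified on $X^{\rm aff}_{L_0}$ and reduces to the class \eqref{u}.

Choose a discrete valuation ring $\cO$ with fraction field $L_0$ that dominates $\ZZ_{(3)}$. Let $\mathcal V$ be the $\cO$-smooth locus of $\{W\circ\varphi=0\}\subset\Aa^N_{\cO}$. Its geometric special fiber is $V\times\Aa^{N-8}$. At the generic point of the special fiber, $\nu$, $\det A$ and $g$ are units, and $\nu A$ reduces to $\langle1,a_1,\dots,a_4\rangle$. Lifting this diagonalization shows that $u$ has the value $u_0$ there.

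By \ref{spec} and homotopy invariance, $u_0$ is the reduction of a class $\bar w\in H^4_{\nr}(V,\ZZ/m)$. The integer $e$ of \ref{model} does not depend on the field $k$, since one may take $K'$ to be multiquadratic of bounded degree. For large $m$ we therefore have $\frac m2\bar w=0$. Then $u_0=0$ by \eqref{red}, which contradicts \ref{model}(1).

In particular $u$ does not lift modulo $m$ on $X$. As $\dim X\geq7$, we have $H^5(X,\ZZ)=0$ and $H^6(X,\ZZ)=\ZZ$. Now apply \ref{unram} and \ref{bo}.
\end{proof}

\section{Cones and joins}

Higher dimensions are reached by two constructions. The first raises the dimension by $2$ and the codimension by $1$.

\begin{prop}\label{cone}
Let $X=\{f=0\}\subset\PP^{n+1}$ be smooth of degree $d\geq2$, and let $X'=\{f+s^d-t^d=0\}\subset\PP^{n+3}$. Then $X'$ is smooth and $\CH^i(X)$ is a direct summand of $\CH^{i+1}(X')$.
\end{prop}

\begin{proof}
Smoothness is clear. If $\omega^d=1$, the hyperplane $t=\omega s$ cuts $X'$ in a cone over $X$. Blowing up the vertex gives a $\PP^1$-bundle $\pi_\omega\colon J_\omega\to X$ and a map $j_\omega\colon J_\omega\to X'$. The map $j_{1*}\pi_1^*$ sends a subvariety $Z\subset X$ to the cone over $Z$ in the hyperplane $t=s$. Fix $\omega\neq1$. This cone misses the vertex of $j_\omega(J_\omega)$, and it meets the hyperplane $t=\omega s$ transversally in $Z$. Hence $\pi_{\omega*}j_\omega^*$ is a left inverse of $j_{1*}\pi_1^*$.
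\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Start from \ref{seven} and apply \ref{cone} repeatedly.
\end{proof}

The second construction raises the dimension by $10$ and the codimension by only $4$. It needs a cycle that survives multiplication by cycles on other varieties, and we obtain one from $\cW$.

\begin{lem}\label{tors}
$\CH^j(\cW^\circ)_{\QQ}=0$ for $j=1,2,3$.
\end{lem}

\begin{proof}
It suffices to treat $\cW$. The projection $\cW\to\Aa^{20}$ is flat away from the origin, and the fiber over the origin has codimension $19$. Let $Z\subset\cW$ be a subvariety of codimension $j$. Let $b$ be the generic point of its image, of codimension $c\leq j$. We use descending induction on $c$. It is enough to show that the fiber $\cW_b$ is irreducible when $c=j$, for then a multiple of $Z$ is pulled back from $\Aa^{20}$, and that $\CH^{j-c}(\cW_b)_{\QQ}=0$ when $c<j$.

If $b\notin B$, the fiber is an affine space. If $b\in B$, it is the product of an affine space and the cone over a smooth quadric, defined by a form of rank $r=\operatorname{rank}F$. Such a cone is irreducible if $r\geq3$, and its rational Chow groups vanish in codimensions strictly between $0$ and $(r-2)/2$. So we need $r\geq 7,5,3$ for $c=1,2,3$ respectively.

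For $c=1$ we have $r=8$ by \ref{pfister}. For $c=3$ we have $r\geq\operatorname{rank}A\geq3$. For $c=2$ we are done if $A$ is invertible. Otherwise $b$ is a generic point of $\{\det A=\nu=0\}$, so $A$ has rank $4$ and $Av\neq0$. We may then take $A=\diag(a_1,\dots,a_4,0)$ and $v_1\neq0$. The restriction of $F$ to the variables $x$ and $S_{15}$ is
\[
a_1x_1^2+\dots+a_4x_4^2+2S_{15}(v_1x_5-v_5x_1)+a_2a_3a_4S_{15}^2,
\]
which has rank $6$.
\end{proof}

Now let $N=9$, and name the affine coordinates $a_1,\dots,a_4,x_1,x_2,x_3,x_5,y$. Let $\varphi_1$ be the substitution given by
\[
A=\diag(a_1,a_2,a_3,a_4,1),\quad v=e_5,\quad x=(x_1,x_2,x_3,1,x_5)^T,\quad S=0,\quad y=y .
\]
The part of $X_{\varphi_1}^{\rm aff}$ on which all $a_i$ are invertible is
\[
X_0=\{a_1x_1^2+a_2x_2^2+a_3x_3^2+a_4+x_5^2+y(a_1a_2a_3a_4-1)=0\}\subset\Gm^4\times\Aa^5 .
\]
The equation shows that $X_0$ is smooth and that $\varphi_1$ maps it into $\cW^\circ$.

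\begin{lem}\label{cycle}
There is a class $z\in\CH^3(\cW^\circ)$ whose pullback $z_0\in\CH^3(X_0)$ is not divisible by $2$.
\end{lem}

\begin{proof}
Let $T\subset\Gm^4$ be the divisor $a_1a_2a_3a_4=1$. Its function field is $\kappa=\CC(a_1,a_2,a_3)$. Let $b\in B$ be the image of its generic point; $B$ is smooth at $b$. By \ref{pfister}, over $\cO_{B,b}$ the form $F$ is a unit multiple of $\Nrd(p)+c\Nrd(q)$. Here $c$ is a unit, $\Nrd$ is the reduced norm of a quaternion algebra $D$, and $(x,S)\mapsto(p,q)\in D\oplus D$ is a linear surjection. Put
\[
Z=\{\Nrd(p)=\Nrd(q)=0,\ \bar pq=0\}.
\]
After splitting $D$, these equations say that the $2\times4$ matrix $(p\,|\,q)$ has rank at most $1$. So $Z$ is flat over $\cO_{B,b}$ and has codimension $2$ in $\{F=0\}$. Let $z$ be the class of the closure of $Z\times\Aa^1_y$ in $\cW^\circ$.

Let $X_{\cO}$ be the restriction of $X_0$ to the local ring $\cO$ of $T$ in $\Gm^4$. Its generic fiber is an affine space $\Aa^4$ over a field, so $\CH^3$ and the higher Chow group $\CH^3(-,1)$ of this fiber vanish. Its special fiber is $(Q_3\setminus Q_2)\times\Aa^1$, where
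\[
Q_3=\{a_1x_1^2+\dots+a_4x_4^2+x_5^2=0\}\subset\PP^4_\kappa,\qquad Q_2=Q_3\cap\{x_4=0\}.
\]
The localization sequence \cite{Bl} gives $\CH^3(X_{\cO})\cong\CH^2(Q_3\setminus Q_2)$.

The quadric $Q_3$ is a linear section of the quadric $Q_6\subset\PP^7_\kappa$ of the anisotropic form $\pf{a_1,a_2,a_3}$. The fiber of $Z$ over $b$ defines a twisted Segre variety $Z_b\subset Q_6$, a form of $\PP^1\times\PP^3$. The divisor $g=0$ of $\cW^\circ$ pulls back to the reduced special fiber of $X_{\cO}$. Hence the isomorphism above takes $z_0$ to the restriction of $[Z_b]$.

We detect this class by an elementary case of Rost's degree formula (compare \cite{Me}). By Springer's theorem, every closed point of $Q_6$ has even degree. For an integral curve $C\subset Q_6$, put
\[
\varepsilon(C)=\chi(\cO_C)+\tfrac12\deg C\ \in\ \ZZ/2 .
\]
The class of $\cO_C$, modulo sheaves of finite support, respects rational equivalence \cite[Example 15.1.5]{Fu}. So $\varepsilon$ is a homomorphism on $\CH_1(Q_6)$, and by pushforward on $\CH_1(Q_3)$.

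The discriminant $a_1a_2a_3$ of $Q_2$ is not a square. So $\CH_1(Q_2)$ is generated by a conic, on which $\varepsilon=1+1=0$. Thus $\varepsilon$ descends to $\CH^2(Q_3\setminus Q_2)$. Its value on the restriction of $[Z_b]$ is $\varepsilon(h^3\cdot[Z_b])$. A general curve section of $Z_b$ is geometrically a rational normal quartic, so this value is $1+2=1$.
\end{proof}

\begin{lem}\label{linear}
$X_0$ is a linear scheme.
\end{lem}

\begin{proof}
The part where $g\neq0$ is $(\Gm^4\setminus T)\times\Aa^4$, which is linear. The rest is $Y\times\Aa^1$. Putting $s=a_2/a_1$, $t=a_3/a_1$, $r=a_1st$ and rescaling the $x_i$ by monomials, we get
\[
Y\cong\{1+sz_1^2+t(z_2^2+sz_3^2)+rz_4^2=0\}\subset\Gm^3\times\Aa^4 .
\]
Let $G_1,G_2$ be functions on a linear scheme $Y'$ such that $\{G_1=0\}$, $\{G_2=0\}$ and their intersection are linear. Then $\{G_1+rG_2=0\}\subset Y'\times\Gm$ is linear, because it is the disjoint union of $\{G_1G_2\neq0\}$ and $\{G_1=G_2=0\}\times\Gm$. We apply this to the variable $r$ and then to $t$. It remains to consider the loci $1+sz_1^2=0$ and $z_2^2+sz_3^2=0$ in $\Gm\times\Aa^3$, and their intersection. Solving for $s$ stratifies each of the three by products of tori and affine spaces.
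\end{proof}

\begin{prop}\label{join}
Let $d\geq7$ be odd. Let $X_1\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$ with an indivisible torsion class $\zeta_1\in\CH^i(X_1)$, where $i<n/2$. Then some smooth hypersurface of degree $d$ and dimension $n+10$ has an indivisible torsion class of codimension $i+4$.
\end{prop}

\begin{proof}
We work over an algebraic closure $\Omega$ of $\CC(\tau)$, which is isomorphic to $\CC$ as a field. Choose a substitution $\varphi'$ over $\CC$ such that $\varphi=\varphi_1+\tau\varphi'$ is good, and put $X_2=X_\varphi\subset\PP^9_\Omega$.

The ring $\CH^*(\cW^\circ)$ is the quotient of the $\Gm$-equivariant Chow ring \cite{EG} by $h$. So $z$ lifts to an equivariant class, and by \ref{tors} the lift is a rational multiple of $h^3$ modulo torsion. Pull it back to $X_2$ and subtract the integer multiple of $h^3$ that has the same cohomology class. This gives a torsion class $\zeta_2\in\CH^3(X_2)$ whose restriction to $X_2^{\rm aff}$ is $\varphi^*z$. Put $\alpha=\zeta_1\times\zeta_2$. We claim that
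\begin{equation}\label{claim}
\alpha\notin2\CH^*(X_1\times X_2)+\sum_j\CH^*(X_1)\times h^j+\sum_jh^j\times\CH^*(X_2).
\end{equation}

Suppose not. Restrict the relation to $X_1\times X_2^{\rm aff}$ and specialize to $X_1\times X_0$ at $\tau=0$ \cite[\S20.3]{Fu}. Then $\alpha$ becomes $\zeta_1\times z_0$, and the hyperplane class of $X_2$ becomes $0$. By \ref{linear} and \eqref{kun}, we obtain an equation $\zeta_1\otimes z_0=h^i\otimes\gamma$ in $\CH^i(X_1)/2\otimes\CH^3(X_0)/2$. Both $\zeta_1$ and $z_0$ are nonzero modulo $2$, so $\zeta_1\equiv h^i$ modulo $2$. This is impossible, because $\zeta_1$ is homologically trivial and $h^i$ generates $H^{2i}(X_1,\ZZ)$. So \eqref{claim} holds.

Let $f_1(\xi)$ and $f_2(\eta)$ define $X_1$ and $X_2$. The hypersurface $X=\{f_1+f_2=0\}\subset\PP^{n+11}$ is smooth. Let $\beta\colon\widetilde X\to X$ be the blowup of $X_1\sqcup X_2$. Then $\widetilde X$ is the divisor $s^df_1+t^df_2=0$ in the $\PP^1$-bundle over $\PP^{n+1}\times\PP^9$ whose points are $(s\xi:t\eta)$. The exceptional divisors are
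\[
E_1=\{t=0\}\cong X_1\times\PP^9,\qquad E_2=\{s=0\}\cong\PP^{n+1}\times X_2 .
\]
Let $\pi\colon J\to X_1\times X_2$ be the restriction of the $\PP^1$-bundle. The inclusion $\iota\colon J\to\widetilde X$ makes $J$ a divisor, and the divisor of $f_1$ on $\widetilde X$ is $J+dE_1$. So $J$ has degree $-d$ on the fibers of $\pi$, and the map $\Psi=\pi_*\iota^*$ satisfies $\Psi(\iota_*\pi^*\alpha)=-d\alpha$.

The class $\zeta=\beta_*\iota_*\pi^*\alpha\in\CH^{i+4}(X)$ is torsion. Suppose that $\zeta=2\zeta'$. Then $\iota_*\pi^*\alpha-2\beta^*\zeta'$ is killed by $\beta_*$, so it comes from $E_1\sqcup E_2$. Each $E_l$ meets $J$ transversally in a section of $\pi$. Hence $\Psi$ sends a class on $E_l$ to its restriction to $X_1\times X_2$. Applying $\Psi$, we find that $d\alpha$ lies in the right side of \eqref{claim}. Since $d$ is odd, so does $\alpha$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
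Put $r=n-2i\geq1$ and $k=\lceil r/2\rceil$. Begin with the hypersurface of \ref{seven}, of dimension $7$ if $r$ is odd and $8$ if $r$ is even. Applying \ref{join} $k-1$ times gives an indivisible torsion class of codimension $4k-1$ on a hypersurface of dimension $2(4k-1)+r$. The inequality $5i>2n$ says that $i\geq2r+1$, so $i\geq4k-1$. Now apply \ref{cone} $i-(4k-1)$ times.
\end{proof}

\section{Some further consequences}

We first check that the numbers $7$ and $3$ in \ref{seven} are optimal.

\begin{prop}\label{sharp}
Let $X$ be a smooth hypersurface of dimension $n$. If $i\leq2$ and $i<n/2$, then $\CH^i(X)$ is torsion-free. In particular, for $n\leq6$ Conjecture \ref{har} is equivalent to its version with rational coefficients.
\end{prop}

\begin{proof}
Only $i=2$ and $n\geq5$ needs an argument. By Merkurjev and Suslin \cite{MS}, the $l$-torsion of $\CH^2(X)$ is a subquotient of $H^3(X,\ZZ/l)$. This group is zero.
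\end{proof}

For Fano hypersurfaces, the known results on unramified cohomology of degree $3$ are vanishing theorems \cite{CT}. Degree $4$ behaves differently.

\begin{cor}
There are smooth Fano hypersurfaces $X$ of degree $7$ in $\PP^8_{\CC}$ and in $\PP^9_{\CC}$, defined over $\QQ$, such that $H^4_{\nr}(X,\ZZ/2)\neq0$.
\end{cor}

\begin{proof}
The class $u$ is unramified by \ref{unram}. It is nonzero by \ref{seven}, since $0$ lifts modulo every $m$.
\end{proof}

Finally we turn to local hypersurfaces. The local form of \ref{har} would say that an isolated hypersurface singularity $R$ has $\CH^i(\Spec R)=0$ for $0<i<(\dim R-1)/2$. For $i=1$ this is Grothendieck's theorem on factoriality. The statement fails for $i=3$, even when $\dim R$ is even.

\begin{cor}\label{local}
There are local hypersurfaces $R$ over $\CC$ with an isolated singularity, of dimension $8$ and of dimension $9$, such that $\CH^3(\Spec R)$ contains an indivisible torsion class.
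\end{cor}

\begin{proof}
Take $X$ as in \ref{seven}. Let $C$ be its affine cone, $R$ the local ring at the vertex, and $C^\circ$ the complement of the vertex. The Gysin sequence gives $H^5(C^\circ,\ZZ)=H^6(C^\circ,\ZZ)=0$. The slice $\xi_0=1$ of $C^\circ$ is $X^{\rm aff}$, so for large $m$ the pullback of $u$ does not lift modulo $m$ on $C^\circ$. By \ref{bo}, $\CH^3(C)=\CH^3(C^\circ)$ contains an indivisible torsion class.

This group is generated by cones over subvarieties of $X$. Specialization to the tangent cone at the vertex \cite[\S5.2]{Fu} fixes each of these and kills every subvariety that misses the vertex. So the surjection $\CH^3(C)\to\CH^3(\Spec R)$ is an isomorphism.
\end{proof}

\begin{rmk}
Since $\theta$ takes values in $\ZZ$, it does not see torsion classes. So \ref{local} is consistent with the vanishing of $\theta$ in even dimension. Our method gives nothing for the degrees $3,4,5,6,8$, and we do not know whether torsion of odd order can occur in the range of \ref{har}.
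\end{rmk}

\begin{thebibliography}{MPSW}

\bibitem[Al]{Al} T. Alexandrou, \emph{Torsion in Griffiths groups}, arXiv:2303.04083.

\bibitem[Bl]{Bl} S. Bloch, \emph{The moving lemma for higher Chow groups}, J. Algebraic Geom. 3 (1994).

\bibitem[BO]{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. 7 (1974).

\bibitem[BvS]{BvS} R.-O. Buchweitz and D. van Straten, \emph{An index theorem for modules on a hypersurface singularity}, Mosc. Math. J. 12 (2012).

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Troisi\`eme groupe de cohomologie non ramifi\'ee des hypersurfaces de Fano}, arXiv:1701.04261.

\bibitem[CO]{CO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).

\bibitem[CV]{CV} J.-L. Colliot-Th\'el\`ene and C. Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. 161 (2012).

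\bibitem[Da]{Da} H. Dao, \emph{Some observations on local and projective hypersurfaces}, Math. Res. Lett. 15 (2008).

\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[EKM]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.

\bibitem[ELV]{ELV} H. Esnault, M. Levine and E. Viehweg, \emph{Chow groups of projective varieties of very small degree}, Duke Math. J. 87 (1997).

\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Equivalence relations on algebraic cycles and subvarieties of small codimension}, Proc. Sympos. Pure Math. 29 (1975), 129--164.

\bibitem[Kar]{Kar} N. Karpenko, \emph{Algebro-geometric invariants of quadratic forms}, Leningrad Math. J. 2 (1991).

\bibitem[Kat]{Kat} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. 366 (1986).

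\bibitem[La]{La} R. Laterveer, \emph{Questions on the Chow ring of complete intersections}, J. Math. Soc. Japan.

\bibitem[Ma]{Ma} S. Ma, \emph{Torsion $1$-cycles and the coniveau spectral sequence}, Doc. Math. 22 (2017).

\bibitem[Me]{Me} A. Merkurjev, \emph{Steenrod operations and degree formulas}, J. Reine Angew. Math. 565 (2003).

\bibitem[MS]{MS} A. Merkurjev and A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[MPSW]{MPSW} W. F. Moore, G. Piepmeyer, S. Spiroff and M. Walker, \emph{Hochster's theta invariant and the Hodge--Riemann bilinear relations}, Adv. Math. 226 (2011).

\bibitem[Pa]{Pa} K. Paranjape, \emph{Cohomological and cycle-theoretic connectivity}, Ann. of Math. 139 (1994).

\bibitem[PV]{PV} A. Polishchuk and A. Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. 161 (2012).

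\bibitem[RC]{RC} \emph{A rationally connected variety with non-trivial Griffiths group}, arXiv:2612.13540.

\bibitem[Ro]{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[Sc]{Sc} C. Schoen, \emph{Some examples of torsion in the Griffiths group}, Math. Ann. 293 (1992).

\bibitem[S1]{S1} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).

\bibitem[S2]{S2} S. Schreieder, \emph{Infinite torsion in Griffiths groups}, arXiv:2011.15047.

\bibitem[Sw]{Sw} G. Schwarz, \emph{Invariant theory of $G_2$ and $\mathrm{Spin}_7$}, Comment. Math. Helv. 63 (1988).

\bibitem[SK]{SK} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[To]{To} B. Totaro, \emph{The motive of a classifying space}, Geom. Topol. 20 (2016).

\bibitem[Voe]{Voe} V. Voevodsky, \emph{Motivic cohomology with $\ZZ/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).

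\bibitem[Voi]{Voi} C. Voisin, \emph{Degree $4$ unramified cohomology with finite coefficients and torsion codimension $3$ cycles}, in Geometry and arithmetic, Eur. Math. Soc., 2012.

\bibitem[Wa]{Wa} M. Walker, \emph{On the vanishing of Hochster's $\theta$ invariant}, Ann. K-Theory 2 (2017).

\end{thebibliography}

\end{document}
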